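\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Blow-up rate without radial symmetry]{Blow-up rate for the supercritical semilinear\\ heat equation without radial symmetry}
\author{Claude}
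\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $u_t=\Delta u+u^p$ in bounded, possibly non-convex domains, for $p$ between the Sobolev and the Joseph--Lundgren exponents. Matano and Merle proved in 2004 that radial solutions have no type II blow-up in this range. We prove the same, in the whole range, for every solution that is even and nonincreasing in each coordinate. Every such blow-up converges to a radial self-similar profile. In place of the zero number, the proof uses a Carleman estimate for Taylor remainders at the blow-up time.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns nonnegative solutions of the Dirichlet problem
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&u_t=\Delta u+u^p &&\mbox{ in }\Omega\times(0,T),\\
&u=0 &&\mbox{ on }\partial\Omega\times(0,T),\\
&u(\cdot,0)=u_0 &&\mbox{ in }\Omega,
\end{aligned}
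\right.
\end{equation}
with $\Omega\subset\R^n$, $n\geq3$ and $u_0\in L^\infty(\Omega)$. A solution with finite maximal existence time $T$ is of type I if
\begin{equation}\label{eq:typeI}
\sup_{0<t<T}(T-t)^{\frac1{p-1}}\|u(\cdot,t)\|_{L^\infty(\Omega)}<\infty,
\end{equation}
and of type II otherwise. Which case occurs depends on the position of $p$ relative to the exponents
\[
p_S:=\frac{n+2}{n-2},\qquad
p_{JL}:=\left\{\begin{aligned}
&1+\frac4{n-4-2\sqrt{n-1}}&&\mbox{ for }n\geq11,\\
&\infty&&\mbox{ for }n\leq10.
\end{aligned}\right.
\]

For $1<p<p_S$ the question is settled. After the work of Giga--Kohn \cite{GK87}, Giga--Matsui--Sasayama \cite{GMS04} and Quittner \cite{Qu21}, Miura--Takahashi--Zhanpeisov \cite{MTZ} proved \eqref{eq:typeI} with no condition on the sign of the solution or on the convexity of the domain. For $p\geq p_{JL}$, radial type II solutions were found by Herrero--Vel\'azquez \cite{HV94} and Seki \cite{Se18}; see \cite{Co17,CMR20} for nonradial ones.

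In the range $p_S<p<p_{JL}$, the theorem of Matano--Merle \cite{MM04} states that radial solutions in a ball are of type I; see also \cite{MM09,Mi11}. Its proof counts intersections with the singular steady state, and is therefore tied to one space variable. For nonradial solutions, \eqref{eq:typeI} is known when $u_t\geq0$ in a convex domain \cite{FM85}, and for solutions close to particular profiles, see for instance \cite{CRS19}. Some condition on the shape of the solution is unavoidable. Positive type II solutions in this range concentrate on a boundary circle in del Pino--Musso--Wei \cite{dPMW21}, on a shrinking sphere in del Pino--Musso--Wei--Zhou \cite{dPMWZ}, and at space infinity, for every $p>p_S$, in Quittner--Souplet \cite{QS}.

We show that the Matano--Merle theorem holds in its full range for a class of solutions with no continuous symmetry. To our knowledge, this is the first result of this kind. Write $x'\preceq x$ if $|x_i'|\leq|x_i|$ for $i=1,\dots,n$, and assume that
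\begin{equation}\label{eq:mono}
x\in\Omega,\quad x'\preceq x\qquad\Longrightarrow\qquad x'\in\Omega,\quad u_0(x')\geq u_0(x)\geq0.
\end{equation}

\begin{theorem}\label{th:main}
Let $n\geq3$ and $p_S<p<p_{JL}$. Let $\Omega$ be a bounded $C^{2+\alpha}$ domain, $0<\alpha<1$, and let $u_0\in L^\infty(\Omega)$. Assume \eqref{eq:mono}. If the solution of \eqref{eq:main} blows up at a finite time $T$, then \eqref{eq:typeI} holds.
\end{theorem}

The domain may be an ellipsoid, or a non-convex set such as a rounded cross. The data are not restricted in size and need not be close to a radial function. The proof also identifies the singularity.

\begin{corollary}\label{cor:profile}
In the situation of Theorem \ref{th:main}, the origin is the only blow-up point, and there is a positive, bounded, radial solution $\Phi$ of
\begin{equation}\label{eq:profile}
\Delta\Phi-\frac y2\cdot\nabla\Phi-\frac{\Phi}{p-1}+\Phi^p=0
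\end{equation}
such that $(T-t)^{1/(p-1)}u(y\sqrt{T-t},t)\to\Phi(y)$ locally uniformly in $\R^n$ as $t\to T$.
\end{corollary}

The solutions in \cite{dPMWZ} are even in each coordinate but not monotone. We make no claim about unbounded domains or about data violating \eqref{eq:mono}.

Two obstacles have to be overcome. (i) No zero number is available. (ii) The singular steady state $U$ has infinitely many stable nonradial modes, and they generate formal solutions that are singular for all times. A type II solution could follow one of them to every order in $T-t$, in which case no asymptotic expansion would exclude it.

We first show by the maximum principle that blow-up limits are radial. It follows that a type II solution has $U$ as a limit, as in the radial theory \cite{MM09}. Next we prove that replacing the singularity of $U$ by a bounded core lowers the energy by a definite amount (Proposition \ref{pro:deficit}). This is a quantitative, nonradial form of the energy comparison between $U$ and bounded profiles in \cite{MM11}. It rests on $p<p_{JL}$, and it takes over the role of the zero number. Together with a monotonicity formula of Weiss type \cite{We99}, it shows that a type II solution must indeed follow a singular formal solution to every order.

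The last step deals with (ii) and is global in space. We apply a backward uniqueness estimate in the spirit of Agmon--Nirenberg \cite{AN67} to the remainders of the Taylor series of $u$ at $t=T$, with constants independent of the order. An iteration then shows that this series converges to $u$. Its sum is singular at the origin before time $T$, which is absurd.

Section \ref{sec:radial} treats the blow-up limits and Section \ref{sec:deficit} the energy deficit. Section \ref{sec:expansion} contains the expansion (Proposition \ref{pro:expansion}). Section \ref{sec:rate} contains the inductive step (Proposition \ref{pro:step}) and the proofs of Theorem \ref{th:main} and Corollary \ref{cor:profile}.

\section{Radial symmetry of blow-up limits}\label{sec:radial}
From now on $u$ is as in Theorem \ref{th:main}, and $T/2\leq t<T$ unless stated otherwise. Constants $c,C>0$ may depend on $u$. We write $r$ for the modulus of the space variable, fix $r_0$ with $B_{3r_0}\subset\Omega$, and set
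\[
s:=T-t,\quad f(u):=u^p,\quad m:=\frac2{p-1},\quad a:=\frac{n-2}2-m>0.
\]
The singular steady state is $U:=c_pr^{-m}$, where $c_p^{p-1}=m(n-2-m)$. The rescaled solution is $w(y,\tau):=s^{m/2}u(\sqrt s\,y,t)$ with $\tau:=-\log s$, and $\rho(y):=e^{-|y|^2/4}$. This section is devoted to the following statement.

\begin{proposition}\label{pro:limits}
{\rm(i)} The solution is bounded outside every neighborhood of the origin, and
\begin{equation}\label{eq:bound}
u+\varrho|\nabla u|\leq C\varrho^{-m},\qquad\varrho:=\min\{r,\sqrt s\}.
\end{equation}

{\rm(ii)} Every sequence $\tau_j\to\infty$ has a subsequence along which $w(\cdot,\tau_j+\tau)\to\Phi$ in $C^1_{\rm loc}(\R^n\setminus\{0\})$ for all $\tau\in\R$. Here $\Phi$ is either $U$ or a bounded radial solution of \eqref{eq:profile} in $\R^n$.

{\rm(iii)} If the blow-up is of type II, then $U$ is one of these limits.
\end{proposition}

In the next two lemmas, the subscripts in $u_i$, $u_{ij}$, $\Phi_i$ and $\Phi_{ij}$ denote partial derivatives. The use of the mixed derivative has a precedent in Cabr\'e's work on saddle solutions \cite{Ca12}.

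\begin{lemma}\label{lem:pinch}
The solution is bounded outside every neighborhood of the origin. For $i\neq j$, in $\Sigma:=B_{r_0}\cap\{x_i>0,\ x_j>0\}$ we have
\begin{equation}\label{eq:pinch}
u_i\leq0,\qquad u_{ij}\geq Cu_i,\qquad -x_iu_j\leq-Cx_ju_i.
\end{equation}
\end{lemma}

\begin{proof}
By uniqueness, $u$ is even in each variable. Comparison with its reflection in a hyperplane $\{x_i={\rm const}>0\}$ shows that $u(\cdot,t)$ satisfies \eqref{eq:mono}. Let $\cP:=\partial_t-\Delta-f'(u)$. Then $\cP u_i=0$, so $-u_i$ is positive and supercaloric in $\Omega\cap\{x_i>0\}$ for $0<t<T$. By the Hopf lemma for the heat equation,
\begin{equation}\label{eq:hopf}
-u_i\geq cx_i\quad\mbox{ in }B_{2r_0}\cap\{x_i>0\}.
\end{equation}

For the first assertion we localize the argument of Friedman--McLeod \cite{FM85}. Let $\bar x\in B_{r_0}$ with $\bar x_i>0$. Take a cut-off function $\chi\in C_0^\infty(B_{r_0}\cap\{x_i>0\})$ equal to $1$ near $\bar x$, and put $v:=(\chi^mu)^\nu$ with $1<\nu<p$. The term of $\cP v$ containing $\nabla\chi\cdot\nabla u$ is absorbed by the one containing $|\nabla u|^2$, which gives
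\[
\cP v\leq\big(C\chi^{-2}-(p-\nu)u^{p-1}\big)v\quad\mbox{ where }\chi>0.
\]
Thus $\cP v\leq0$ wherever $v$ exceeds some constant $C_1$. For small $\eps>0$, \eqref{eq:hopf} gives $-u_i\geq\eps v$ at $t=T/2$ and wherever $v\leq C_1$. By the maximum principle, this holds up to time $T$. Hence $\partial_iu^{1-\nu}\geq c$ near $\bar x$, and $u$ is bounded near $\bar x$. The first assertion follows by symmetry and monotonicity.

All derivatives of $u$ are now bounded near $\partial B_{r_0}$ up to time $T$. The functions $u_{ij}$ and $Z:=x_ju_i-x_iu_j$ are odd in $x_i$ and in $x_j$. So $|u_{ij}|+|Z|\leq Cx_ix_j$ on the parabolic boundary of $\Sigma\times(T/2,T)$. Since $\cP u_{ij}=f''(u)u_iu_j\geq0$ in $\Sigma$, \eqref{eq:hopf} and the maximum principle give $2u_{ij}-bu_i\geq0$ for a large constant $b$. Consequently
\[
\cP\big[-u_i(1-e^{-bx_j})\big]=be^{-bx_j}(2u_{ij}-bu_i)\geq0.
\]
As $\cP Z=0$, we obtain $|Z|\leq-Cu_i(1-e^{-bx_j})\leq-Cx_ju_i$. This proves \eqref{eq:pinch}.
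\end{proof}

\begin{lemma}\label{lem:radial}
Let $\Phi$ be a locally uniform limit in $\R^n\setminus\{0\}$ of functions $\ell_k^mu(\ell_k\cdot,t_k)$ with $\ell_k\to0$. Assume that $\Phi+\min\{r,1\}|\nabla\Phi|\leq C(1+r^{-m})$ and
\[
\Delta\Phi-\frac\iota2(y\cdot\nabla\Phi+m\Phi)+\Phi^p=0\quad\mbox{ in }\R^n\setminus\{0\},
\]
where either $\iota=1$, or $\iota=0$ and $\Phi/U\to1$ as $r\to\infty$. Then $\Phi$ is radial.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is not constant, so it is positive and smooth. By \eqref{eq:pinch}, $y_iy_j\Phi_{ij}\geq0$ for $i\neq j$, and the smooth functions $-\Phi_i/y_i\geq0$ are comparable with one another. By the strong maximum principle and the Hopf lemma, they are positive in $\R^n\setminus\{0\}$.

Fix $i\neq j$ and put $A:=-y_j\Phi_i$ and $Z:=y_j\Phi_i-y_i\Phi_j$. Then $\Theta:=Z/A$ extends to a smooth bounded function on $\R^n\setminus\{0\}$. The linearized operator maps $Z$ to $0$ and $A$ to $-2\Phi_{ij}$. Therefore
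\begin{equation}\label{eq:Theta}
\nabla\cdot(\rho^\iota A^2\nabla\Theta)=2\rho^\iota A\Phi_{ij}\Theta,\qquad A\Phi_{ij}\geq0.
\end{equation}
Let $\iota=1$. For a cut-off function $\chi$ we get
\[
\int\big(A^2|\nabla(\chi\Theta)|^2+2A\Phi_{ij}\chi^2\Theta^2\big)\rho=\int A^2\Theta^2|\nabla\chi|^2\rho.
\]
Cutting off at $r=\eps$ and $r=1/\eps$ makes the right-hand side $O(\eps^{2a})$. So $\Theta$ is constant and $\Theta\Phi_{ij}=0$. If $\Phi_{ij}\equiv0$, differentiating the equation twice gives $\Phi_i\Phi_j\equiv0$, which is false. Hence $\Theta=0$.

If $\iota=0$, elliptic estimates give $\Theta\to0$ at infinity. Testing \eqref{eq:Theta} with $\chi^2(\pm\Theta-\delta)_+$ for $\delta>0$, we find again that $\Theta=0$. In both cases $Z=0$ for all $i\neq j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:limits}]
(i) By \eqref{eq:pinch}, $-x\cdot\nabla u\geq cr|\nabla u|$ in $B_{r_0}$. So $u$ decreases along outgoing logarithmic spirals that make a small fixed angle with the radial direction. Hence $u(x,t)\leq u(x',t)$ if $|x'|\leq c|x|$ and $|x|\leq r_0$. Kaplan's eigenfunction argument \cite{Ka63} gives $\inf_{B_\ell}u(\cdot,t)\leq C\ell^{-m}$ for $\ell\leq\min\{r_0,\sqrt s\}$, since otherwise $u$ would blow up before $T$. These two facts bound $u$, and parabolic estimates bound $\nabla u$.

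(ii) For $t<t_*\leq T$, consider the Giga--Kohn energy
\[
E_{t_*}(t):=(t_*-t)^{m+1-\frac n2}\int_\Omega\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}+\frac{mu^2}{4(t_*-t)}\Big)e^{-\frac{r^2}{4(t_*-t)}}dx.
\]
The domain is star-shaped about the origin. By \cite[Section 2]{GK87}, $E_{t_*}$ is nonincreasing, $\iint w_\tau^2\rho\,dyd\tau<\infty$, and
\begin{equation}\label{eq:GK}
\Big((t_*-t)^{m-\frac n2}\int_\Omega u^2e^{-\frac{r^2}{4(t_*-t)}}dx\Big)^{\frac{p+1}2}\leq CE_{t_*}(t).
\end{equation}
With \eqref{eq:bound}, this gives subsequential convergence to a solution $\Phi$ of \eqref{eq:profile} in $\R^n\setminus\{0\}$. It is radial by Lemma \ref{lem:radial}.

The remaining alternative is known, see \cite{Qu18}, and we recall the reason. As a function of $z=\log r$, $\varphi:=r^m\Phi$ solves
\[
\varphi''+(2a-\tfrac12e^{2z})\varphi'=c_p^{p-1}\varphi-\varphi^p.
\]
Near $z=-\infty$, the energy $\frac12\varphi'^2-\frac12c_p^{p-1}\varphi^2+\frac1{p+1}\varphi^{p+1}$ is bounded, with derivative at most $-a\varphi'^2$. So $(\varphi,\varphi')$ tends to $(c_p,0)$ or $(0,0)$ as $z\to-\infty$. The first point minimizes the energy, which forces $\Phi=U$. The second is a saddle with unstable exponent $m$. In that case $\Phi$ is bounded, and hence smooth.

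(iii) Choose $\tau_j\to\infty$ with $w(0,\tau_j)=\sup_{\tau\leq\tau_j}w(0,\tau)\to\infty$, and a limit $\Phi$ as in (ii). Let $t_j=T-s_j$ be the corresponding times and $\ell_j:=u(0,t_j)^{-1/m}$. Then $\ell_j^2/s_j\to0$, and $u\leq\ell_j^{-m}$ up to time $t_j$. By parabolic estimates, $u(\cdot,t_j)\geq\ell_j^{-m}/2$ in $B_{c\ell_j}$. So \eqref{eq:GK} gives, for each $\eps>0$ and large $j$,
\[
c\leq E_{t_j+\ell_j^2}(t_j)\leq E_{t_j+\ell_j^2}(t_j-\eps s_j).
\]
By \eqref{eq:bound} and dominated convergence, the right-hand side converges as $j\to\infty$. If $\Phi$ were bounded, the limit would be $O(\eps^m)$. Hence $\Phi=U$.
\end{proof}

\section{Energy deficit near the singular steady state}\label{sec:deficit}
The linearization at $U$ is $L:=\Delta+V$, where
\[
V:=f'(U)=\Big(\frac{(n-2)^2}4+\omega^2\Big)\frac1{r^2},\qquad\omega^2=n-1-(a-1)^2.
\]
The assumption $p<p_{JL}$ means that $\omega^2>0$. For $l\geq2$ let
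\[
\kappa_l:=\sqrt{l(l+n-2)-\omega^2},\qquad\gamma_l:=\kappa_l-a.
\]
Since $\kappa_2^2=n+1+(a-1)^2$, we have $\kappa_2>\max\{1,a\}$. We put $q:=\min\{p-1,1\}$ and fix $\gamma$ and $\theta$ with
\[
0<2\theta<\gamma<1,\qquad1<a+\gamma<\kappa_2,\qquad3\theta\leq\frac{2q(a-\theta)}{n+2}.
\]
In particular $2\theta<a$ and $r^{\gamma-2-m}\in L^2_{\rm loc}(\R^n)$. A function $\phi$ is called even if $\phi(-x)=\phi(x)$. We write $\bar\phi$ for its spherical mean and $\|\phi\|_A$ for its norm in $L^2(A)$. Differential operators are applied away from the origin. For $P\geq0$ and $P+Y\geq0$, set
\[
\cN=\cN(P,Y):=f(P+Y)-f(P)-f'(P)Y,\qquad\cG=\cG(P,Y):=\int_0^Y\cN(P,z)\,dz.
\]

Let $O$ be $B_1$ or $\Omega$, and let $v:=\ell^mu(\ell\,\cdot,t)$ with $0<\ell\leq1$ and $\ell O\subset\Omega$. Let $P\geq0$ be an even function, and assume that
\begin{equation}\label{eq:hyp}
v+P+r|\nabla v|+r|\nabla P|\leq C_0r^{-m},\qquad|P-U|\leq C_0r^{\gamma-m}\quad\mbox{ in }O.
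\end{equation}
We define
\begin{equation}\label{eq:lambda}
\begin{gathered}
Y:=v-P,\qquad\lambda:=\|r^{-1-\theta}Y\|_O^{1/(a-\theta)},\\
\cM:=\|Y\|_O+\|\Delta Y+f(v)-f(P)\|_O.
\end{gathered}
\end{equation}
One should think of $\lambda$ as the radius of the core in which $v$ departs from $P$. Our aim is the lower bound \eqref{eq:deficit}.

\begin{proposition}\label{pro:deficit}
There exist $c,C,\delta>0$, depending on $C_0$ but not on $\ell$, $t$ or $P$, such that $\lambda\leq C\|Y\|_O^{1/(1+a)}$ and
\begin{equation}\label{eq:N}
\begin{gathered}
\|r^{1+\theta}\cN\|_O\leq C\lambda^{a+\theta},\qquad\int_Or^{-\frac{n-2}2}|\cN|\leq C\lambda^a,\\
\int_O(|\cG|+|Y\cN|)\leq C\lambda^{2a}.
\end{gathered}
\end{equation}
If moreover $\|Y\|_O\leq\delta$, then for $\iota=0,1$,
\begin{equation}\label{eq:deficit}
\int_O(2\cG-Y\cN)\rho^\iota\geq c\lambda^{2a}-C\lambda^{2\theta}\cM^2.
\end{equation}
\end{proposition}

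We need a weighted estimate of Kondrat'ev type \cite{Ko67} and an identity of Pohozaev type.

\begin{lemma}\label{lem:weight}
Let $0<|\vartheta|<\kappa_2$ and $\ell>0$. If $\phi$ is even and $r^{-1-\vartheta}\phi\in L^2(B_{2\ell})$, then
\[
\|r^{-1-\vartheta}\phi\|_{B_\ell}\leq C\|r^{1-\vartheta}L\phi\|_{B_{2\ell}}+C\|r^{-1-\vartheta}\phi\|_{B_{2\ell}\setminus B_\ell},
\]
with $C$ independent of $\ell$.
\end{lemma}

\begin{proof}
By a cut-off and the interior gradient estimate, we may assume that $\phi$ has compact support in $B_{2\ell}$. Expand $r^{(n-2)/2-\vartheta}\phi$ in spherical harmonics, whose degrees $l$ are even, and take the Fourier transform in $\log r$. The operator $r^2L$ becomes multiplication by $(\vartheta+\ii\xi)^2+\omega^2-l(l+n-2)$, which is bounded away from zero. Plancherel's theorem concludes the proof.
\end{proof}

\begin{lemma}\label{lem:poho}
Let $U+Y\geq0$ be a radial steady state in $\R^n\setminus\{0\}$ with $Y\not\equiv0$. Assume that $|Y|+r|\nabla Y|\leq Cr^{-m}$, and that $r^mY=O(r^{-\eps})$ at infinity for some $\eps>0$. Then $\int_{\R^n}(2\cG-Y\cN)>0$, where $P=U$.
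\end{lemma}

\begin{proof}
Let $z=\log r$, $\varphi:=r^{(n-2)/2}Y$ and $\Gamma(z,\varphi):=r^n\cG=e^{2az}\cG(c_p,e^{-az}\varphi)$. The equation reads $\varphi''+\omega^2\varphi+\Gamma_\varphi=0$, so
\[
\frac d{dz}\Big(\frac{\varphi'^2+\omega^2\varphi^2}2+\Gamma\Big)=\Gamma_z=ar^n(2\cG-Y\cN).
\]
The bracket tends to $0$ as $z\to-\infty$. As $z\to\infty$ we have $\Gamma_\varphi=O(e^{-q\eps z})\varphi$ and $\Gamma=O(e^{-q\eps z})\varphi^2$. Since $\omega^2>0$ and $\varphi\not\equiv0$, Gronwall's inequality shows that the bracket has a positive limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:deficit}]
For every $\varrho>0$ we have $\lambda^{a-\theta}\leq C\varrho^{a-\theta}+\varrho^{-1-\theta}\|Y\|_O$. The choice $\varrho^{1+a}=\|Y\|_O$ gives the bound on $\lambda$.

On $A_\varrho:=O\cap\{\varrho<r<2\varrho\}$ we have $\|Y/r\|_{A_\varrho}\leq C\min\{\varrho^a,\lambda^{a-\theta}\varrho^\theta\}$. Interpolation with the gradient bound in \eqref{eq:hyp} yields
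\begin{equation}\label{eq:point}
r^m|Y|\leq C(\lambda/r)^{\frac{2(a-\theta)}{n+2}}.
\end{equation}
Moreover $|\cN|\leq Cr^{-2}|Y|(r^m|Y|)^q$ and $|\cG|\leq Cr^{-2}Y^2(r^m|Y|)^q$. By the choice of $\theta$,
\begin{equation}\label{eq:dyadic}
\begin{aligned}
\|r\cN\|_{A_\varrho}&\leq C\lambda^a\min\{\varrho/\lambda,\lambda/\varrho\}^{2\theta},\\
\int_{A_\varrho}(|\cG|+|Y\cN|)&\leq C\lambda^{2a}\min\{\varrho/\lambda,\lambda/\varrho\}^{\theta}.
\end{aligned}
\end{equation}
Summing over dyadic $\varrho$ proves \eqref{eq:N}.

Suppose that \eqref{eq:deficit} fails with $c=\delta=1/j$ and $C=j$ for every $j$. By \eqref{eq:N}, we obtain a sequence along which
\begin{equation}\label{eq:contra}
\lambda\to0,\qquad\cM=o(\lambda^{a-\theta}),\qquad\limsup\lambda^{-2a}\int_O(2\cG-Y\cN)\rho^\iota\leq0.
\end{equation}
Apply Lemma \ref{lem:weight} with $\vartheta=\theta$ in a small fixed ball. The term $(f'(P)-V)Y=O(r^{\gamma-2}|Y|)$ is absorbed, and we get $\lambda^{a-\theta}\leq C\|r^{1-\theta}\cN\|_O+C\cM$. Thus
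\begin{equation}\label{eq:nontrivial}
\|r^{1-\theta}\cN\|_O\geq c\lambda^{a-\theta}.
\end{equation}
A subsequence of $\lambda^mY(\lambda\,\cdot)$ converges locally uniformly in $\R^n\setminus\{0\}$ to some $Y_\infty$, and $\lambda^mP(\lambda\,\cdot)\to U$. By \eqref{eq:dyadic} and \eqref{eq:nontrivial}, $Y_\infty\not\equiv0$. After rescaling, $\Delta Y+f(v)-f(P)$ has $L^2$ norm at most $\lambda^{1-a}\cM\to0$. So $U+Y_\infty$ is a steady state. It is radial by \eqref{eq:point} and Lemma \ref{lem:radial}. By \eqref{eq:dyadic}, the last quantity in \eqref{eq:contra} converges along this subsequence to the integral of Lemma \ref{lem:poho}, which is positive. This is a contradiction.
\end{proof}

\section{Expansion at the blow-up time}\label{sec:expansion}
In this section and the next, we assume that
\begin{equation}\label{eq:assume}
\mbox{$U$ is one of the limits in Proposition \ref{pro:limits} (ii).}
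\end{equation}
We regard $u$ as a function of $(x,s)$, so that $u_s+\Delta u+f(u)=0$. Let $d:=\dist(\cdot,\partial\Omega)$. Away from the origin, $cd\leq u\leq Cd$ up to $s=0$, and hence $|f^{(j)}(u)|d^j\leq C_j$ for all $j$. Repeated local $W^{2,1}_\nu$ estimates for difference quotients in time, with $\nu$ large, show that all $\partial_s^ku$ and $\nabla\partial_s^ku$ are continuous on $(\overline\Omega\setminus\{0\})\times[0,T/2]$. We may therefore define
\[
\phi_k:=\frac1{k!}\partial_s^ku\Big|_{s=0},\qquad P_M:=\sum_{k=0}^M\phi_ks^k,\qquad R_M:=u-P_M.
\]
These functions are even and vanish on $\partial\Omega$. We shall prove that the expansion remains valid across the origin.

\begin{proposition}\label{pro:expansion}
We have $u+r|\nabla u|\leq Cr^{-m}$ and $\phi_0\geq cr^{-m}d$. For each $\gamma'<\gamma_2$ and each $\phi\in\{\phi_0-U,\phi_1,\phi_2,\dots\}$,
\begin{equation}\label{eq:coef}
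\sup_\Omega r^{m-\gamma'}(|\phi|+r|\nabla\phi|)<\infty.
\end{equation}
For each $M\geq0$,
\begin{equation}\label{eq:rem}
\|r^{-\theta}\nabla R_M\|_\Omega=O(s^{M+1}),\qquad\int_0^{T/2}s^{-2M}\|\partial_sR_M\|_\Omega^2\,ds<\infty.
\end{equation}
\end{proposition}

We begin with singular approximate solutions. Let $\cA$ be the algebra spanned by the terms $r^\nu(\log r)^j\varphi(x/r)s^k$, where $\nu\geq\gamma_2$ is real, $j,k\geq0$ are integers and $\varphi$ is an even polynomial. The weight of such a term is $\nu+2k$. For $P=U(1+\psi)$ with $\psi\in\cA$,
\begin{equation}\label{eq:formal}
\begin{gathered}
r^2U^{-1}\big(P_s+\Delta P+f(P)\big)=\cD\psi+c_p^{p-1}\sum_{j\geq2}\binom pj\psi^j,\\
\cD:=r^2\partial_s+(r\partial_r)^2+2ar\partial_r+\Delta_{S^{n-1}}+(p-1)c_p^{p-1}.
\end{gathered}
\end{equation}
We say that $P$ has order $K\geq1$ if all terms of weight at most $2K+1$ on the right-hand side cancel. In that case, for small $r$,
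\begin{equation}\label{eq:residual}
|P_s+\Delta P+f(P)|\leq Cr^{\gamma-2-m}(r^2+s)^K.
\end{equation}

Every term of $\cA$ is the image under $\cD$ of a sum of terms of the same weight. Indeed, on $r^\nu$ times a spherical harmonic times polynomials in $\log r$, the operator $\cD-r^2\partial_s$ acts as an ordinary differential operator with constant coefficients, so it is onto. The remaining part $r^2\partial_s$ lowers the degree in $s$. Correcting errors successively, with a gain of $\gamma_2$ in the weight each time, we obtain the following fact.
\begin{equation}\label{eq:modify}
\begin{minipage}{0.82\textwidth}
If $P$ has order $K$, and $\psi\in\cA$ has weight $2\mu$ and $\cD\psi=0$, then $P+U(\psi+\psi')$ has order $K$ for some $\psi'\in\cA$ whose terms have weight at least $2\mu+\gamma_2$.
\end{minipage}
\end{equation}

Let $P=U(1+\psi)$ have order $K$. Take a radial cut-off function $\chi$, equal to $1$ near the origin, whose support lies in $B_{r_0}$ and is so small that $|\chi\psi|\leq1/2$. Until the end of the proof of Lemma \ref{lem:decay}, $v$ and $P$ denote $\chi u$ and $U(1+\chi\psi)$ rescaled in the same way as $w$. Also $r=|y|$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\rho\,dy)$. We have
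\[
0\leq v\leq C(1+r^{-m}),\qquad P\geq U/2,\qquad|P-U|+|P_\tau|\leq Cs^{\gamma/2}r^\gamma U.
\]
By \eqref{eq:residual}, the difference $Y:=v-P$ satisfies
\begin{equation}\label{eq:Y}
\begin{gathered}
Y_\tau=\cR+F,\qquad\|F\|\leq Ce^{-K\tau},\\
\cR:=\cL Y+(f'(P)-V)Y+\cN,\qquad\cL:=L-\tfrac12(y\cdot\nabla+m).
\end{gathered}
\end{equation}
Condition \eqref{eq:hyp} holds with $O=B_1$ for large $\tau$. We define $\lambda$ and $\cM$ by \eqref{eq:lambda}, and set
\[
\begin{gathered}
\cS:=\|Y\|^2+\|\cR\|^2+\lambda^{2a},\qquad D:=\int_{\R^n}(2\cG-Y\cN)\rho,\\
\cE:=\int_{\R^n}\Big(\frac{|\nabla Y|^2}2+\frac m4Y^2-\frac{f'(P)}2Y^2-\cG\Big)\rho.
\end{gathered}
\]
Since $a>0$, the origin does not contribute when we integrate by parts. We find
\begin{equation}\label{eq:ident}
\langle Y,\cR\rangle=-2\cE-D,\qquad\cE'=-\langle\cR,Y_\tau\rangle-\int\cN P_\tau\rho.
\end{equation}

For $\mu\geq0$, let $\cH_\mu$ be the span of the functions $r^{\gamma_l-m}L_j^{(\kappa_l)}(r^2/4)\varphi_l(y/r)$ with $\gamma_l+2j=2\mu$. Here $L_j^{(\kappa)}$ is a Laguerre polynomial and $\varphi_l$ is a spherical harmonic of even degree $l\geq2$. These functions solve $(\cL+\mu)h=0$. The space $\cH_\mu$ is finite dimensional, and it is trivial except for a sequence of positive values of $\mu$ tending to infinity. Let $\Pi_\mu$ be the orthogonal projection onto $\cH_\mu$.

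\begin{lemma}\label{lem:coercive}
Fix $\mu\geq0$. As $\tau\to\infty$ and $\|Y\|\to0$,
\begin{gather}
c\lambda^{2a}-o(\cS)\leq D\leq C\cS,\qquad\int|\cN P_\tau|\rho=o(\cS),\label{eq:D}\\
\cS\leq C\big(\|\cR+\mu Y\|^2+\lambda^{2a}+\|\Pi_\mu Y\|^2\big).\label{eq:coercive}
\end{gather}
\end{lemma}

\begin{proof}
Multiply $\cR$ by $\min\{r,1\}^2Y\rho$ and use $|f(v)-f(P)|\leq C(1+r^{-2})|Y|$. This bounds the first term in
\begin{equation}\label{eq:tight}
\|\min\{r,1\}\nabla Y\|^2+\|rY\|^2+\cM^2+\|r^{\theta-1}Y\|^2\leq C\cS.
\end{equation}
The second term is then bounded by the Gaussian inequality $\|r\phi\|\leq C(\|\nabla\phi\|+\|\phi\|)$, and the third by the definition of $\cR$. For the fourth we use Lemma \ref{lem:weight} with $\vartheta=-\theta$ and \eqref{eq:N}.

Outside $B_1$, the function $Y$ is bounded and tends to $0$ locally uniformly, and $|\cG|+|Y\cN|\leq C|Y|^{2+q}$. By \eqref{eq:tight}, this region contributes $o(\cS)$ to $D$. Proposition \ref{pro:deficit} now gives the bounds on $D$. Also $P|\cN|\leq C(P+v)^{p-1}Y^2$, so $|\cN P_\tau|\leq Cs^{\gamma/2}r^\gamma(1+r^{-2})Y^2$. This proves \eqref{eq:D}.

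If \eqref{eq:coercive} fails, there is a sequence along which the sum in brackets is $o(\|Y\|^2)$ and $\cS\leq C\|Y\|^2$. By \eqref{eq:tight}, a subsequence of $Y/\|Y\|$ converges in $L^2(\rho\,dy)$ to an even function $h$ with
\[
\|h\|=1,\qquad\|r^{\theta-1}h\|<\infty,\qquad(\cL+\mu)h=0,\qquad\Pi_\mu h=0.
\]
As a function of $z=\log r$, $\varphi:=r^{(n-2)/2}\bar Y$ satisfies
\[
\varphi''+\omega^2\varphi=O(e^{2z})(|\varphi|+|\varphi'|)+r^{\frac{n+2}2}(\cL+\mu)\bar Y,
\]
and $\varphi,\varphi'\to0$ as $z\to-\infty$. By Gronwall's inequality, \eqref{eq:N} and \eqref{eq:tight}, for each $\varrho>0$,
\[
\sup_{r\leq\varrho}|\varphi|\leq C_\varrho\int_{B_\varrho}r^{-\frac{n-2}2}|(\cL+\mu)Y|=o(\|Y\|).
\]
Hence $\bar h=0$. For $l\geq2$, the bound on $r^{\theta-1}h$ excludes the behavior $r^{-(n-2)/2-\kappa_l}$ at the origin. So each component of $h$ of degree $l$ is $r^{\gamma_l-m}$ times a Kummer function of $r^2/4$. It lies in $L^2(\rho\,dy)$ only if this function is a polynomial. Thus $h\in\cH_\mu$, a contradiction.
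\end{proof}

Let $\mu(P)$ be the supremum of all $\mu$ with $\int^\infty e^{2\mu\tau}\cS\,d\tau<\infty$. By \eqref{eq:Y}, $\|Y\|=O(e^{-\mu\tau})$ for $\mu<\min\{\mu(P),K\}$.

\begin{lemma}\label{lem:decay}
For each $K\geq1$ there exists $P$ of order $K$ with $\mu(P)\geq K$.
\end{lemma}

\begin{proof}
We first take $P=U$. By \eqref{eq:assume} and \eqref{eq:bound}, $\cE$ and $\|Y\|$ tend to $0$ along a sequence $\tau_j$. Since $\cE'\leq\|F\|^2$, we get $\cE\geq-Ce^{-2K\tau}$. Put $J:=\cE+\|Y\|^2+C_1e^{-2K\tau}$ with $C_1$ large, so that $J\geq\|Y\|^2$. By \eqref{eq:ident} and Lemma \ref{lem:coercive} with $\mu=0$,
\[
J'=-\|\cR\|^2-2D-4\cE+\langle2Y-\cR,F\rangle-2KC_1e^{-2K\tau}\leq-c(\cS+J)
\]
as long as $\tau$ is large and $J$ is small. Starting from a large $\tau_j$, we see that $J$ stays small and decays exponentially. Hence $\mu(U)>0$.

Now let $P$ have order $K$, with $0<\mu:=\mu(P)<K$. Below, $\eps$ denotes small positive constants. For $h\in\cH_\mu$, we have $(1+r^{-2})h\in L^{2+\eps}(\rho\,dy)$ because $\kappa_2>1$. Also $|\cN|\leq C(1+r^{-2})|Y|^{1+\eps}$. Therefore \eqref{eq:Y} and H\"older's inequality give
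\[
\Big|\Big(\frac d{d\tau}+\mu\Big)\langle Y,h\rangle\Big|\leq C\big(\|Y\|^{1+\eps}+s^{\gamma/2}\|Y\|+e^{-K\tau}\big)=O(e^{-(\mu+\eps)\tau}).
\]
So $\Pi_\mu Y=e^{-\mu\tau}h_*+O(e^{-(\mu+\eps)\tau})$ for some $h_*\in\cH_\mu$. The function $e^{-\mu\tau}h_*$ is the rescaling of $U\psi$ for some $\psi$ as in \eqref{eq:modify}. Let $\tilde P$ be the approximate solution given by \eqref{eq:modify}, with $\tilde P=P$ if $h_*=0$. Passing from $P$ to $\tilde P$ changes $\|Y\|$, $\|Y_\tau\|$ and $\lambda^{a-\theta}$ by $O(e^{-\mu\tau})$. Hence $\mu(\tilde P)\geq\mu$, and for $\tilde P$ we have $\Pi_\mu Y=O(e^{-(\mu+\eps)\tau})$.

Consider $\cW:=\cE-\frac\mu2\|Y\|^2$ for $\tilde P$. By \eqref{eq:ident},
\[
\cW'+2\mu\cW=-\|\cR+\mu Y\|^2-\mu D-\int\cN\tilde P_\tau\rho-\langle\cR+\mu Y,F\rangle,
\]
and $|\cW|\leq C\cS$. For $0<\eps'\ll\eps$, Lemma \ref{lem:coercive} gives
\[
\cW'+2(\mu\pm\eps')\cW\leq-c\cS+Ce^{-2(\mu+\eps)\tau}.
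\]
The function $e^{2(\mu-\eps')\tau}\cW$ is integrable. Integrating the inequality with the minus sign up to infinity, we get $\cW\geq-Ce^{-2(\mu+\eps)\tau}$. The inequality with the plus sign then gives $\mu(\tilde P)\geq\mu+\eps'$.

In particular $\tilde P\neq P$, so $\cH_\mu\neq\{0\}$. Only finitely many such $\mu$ lie below $K$. Starting from $U$, we thus reach $\mu(P)\geq K$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:expansion}]
We return to the original variables. By Lemma \ref{lem:decay}, $w\to U$ locally uniformly in $\R^n\setminus\{0\}$. For $b$ large and $\eps$ small, independently of $s_0$, the function
\[
\big(3U+\eps s_0^{-m/2}\big)\Big(1-\frac{bs}{r^2}-\frac s{8s_0}\Big)
\]
is a supersolution of \eqref{eq:main} in $\{r^2\geq8bs,\ 0<s\leq s_0\}$. For small $s_0$ it lies above $u$ on the parabolic boundary, because $w\to U$ and $w$ decreases along rays. Together with \eqref{eq:bound}, this gives $u\leq Cr^{-m}$, and the gradient bound follows.

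Fix a large $J$. Take $K\gg J$ and $P$ from Lemma \ref{lem:decay}, and let $Z:=u-P$ in a small ball $B_{r_1}$. Then $|Z_s+\Delta Z|\leq Cr^{-2}|Z|+Cr^J$. For each fixed $b\geq1$, interpolation between the decay of $\|Y\|$ and the gradient bound gives $|Z|\leq Cr^J$ for $s\leq r^2\leq2bs$. For $b$ large, a multiple of $r^J(1-bs/r^2)$ is a barrier in $\{2bs\leq r^2\leq r_1^2\}$. So $|Z|\leq Cr^J$ for $\sqrt s\leq r\leq r_1$.

In this region $u$ is comparable to $U$, so all its derivatives obey scale invariant bounds where $r\geq2\sqrt s$. We interpolate again and enlarge $K$. Then all derivatives of $Z$ up to any prescribed order are $O(r^J)$ for $2\sqrt s\leq r\leq r_1/2$. In $B_{2\sqrt s}$ we have
\[
\|r^{-\theta}\nabla Z\|_{B_{2\sqrt s}}=O(s^J),\qquad\int_0s^{-2J}\|Z_s\|^2_{B_{2\sqrt s}}\,ds<\infty.
\]
The first bound follows by interpolation with $|\nabla^iZ|\leq Cr^{-m-i}$ for $i\leq2$. The second follows from the first and the integrability of $e^{2\mu\tau}\|Y_\tau\|^2$ for $\mu<K$.

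Thus, for $k$ in any prescribed range, $\phi_k$ differs from the coefficient of $s^k$ in $P$ by $O(r^J)$, and so do the gradients. This proves \eqref{eq:coef} and the lower bound on $\phi_0$. Near the origin, $R_M$ is the sum of the Taylor remainders of $P$ and of $Z$. The first satisfies \eqref{eq:rem} by inspection. For $J\gg M$ the second does too, by Taylor's formula where $r\geq2\sqrt s$, and by the bounds above in $B_{2\sqrt s}$. Away from the origin, \eqref{eq:rem} is Taylor's formula.
\end{proof}

\section{Nonexistence of type II blow-up}\label{sec:rate}
We still assume \eqref{eq:assume}, and we make Proposition \ref{pro:expansion} quantitative. In this section, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Omega)$, and
\[
\|\phi\|_*:=\sup_\Omega r^{m-\gamma}(|\phi|+r|\nabla\phi|),\qquad\eta:=\frac\theta{2+2a}.
\]
Given a small $\eps>0$, we call a pair $(M,\sigma)$ admissible if
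\begin{equation}\label{eq:adm}
\begin{gathered}
\sigma^k\|\phi_k\|_*\leq\eps k^{-6}\quad(1\leq k\leq M),\qquad\sigma^M\|\phi_{M+1}\|\leq1,\\
\int_0^\sigma(\sigma/s)^{2M}\|\partial_sR_M\|^2ds\leq(\sigma/M)^{4/\eta}.
\end{gathered}
\end{equation}
The inductive step multiplies $M$ by a fixed factor, at a small cost in $\sigma$.

\begin{proposition}\label{pro:step}
There exist $\eps,\sigma_*,K_*,M_*>0$ with the following property. If $(M,\sigma)$ is admissible, $M\geq M_*$ and $\sigma\leq\sigma_*$, then $(M',\sigma')$ is admissible for
\[
\sigma':=\sigma(\sigma/M)^{K_*/M}\quad\mbox{ and some }\quad M'\geq(1+\eta/2)M.
\]
\end{proposition}

Let $(M,\sigma)$ be admissible, with $\eps$, $\sigma$ and $1/M$ small, and put $N:=\lfloor(1+\eta)M\rfloor$. Constants $c$ and $C$ are independent of $\eps$, $M$, $\sigma$ and of all indices. The letter $\Lambda$ stands for $(M/\sigma)^C$, where $C$ may change from line to line.

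Let $P:=P_M$ and $Y:=R_M$. Since $\phi_k$ vanishes on $\partial\Omega$, we have $|\phi_k|\leq C\|\phi_k\|_*r^\gamma\phi_0$. Hence, for $s\leq\sigma$,
\begin{equation}\label{eq:P}
\phi_0/2\leq P\leq2\phi_0,\qquad|sP_s|\leq CP,
\end{equation}
and \eqref{eq:hyp} holds with $O=\Omega$, $\ell=1$ and a fixed $C_0$. We have
\begin{equation}\label{eq:Yeq}
Y_s+\Delta Y+f'(P)Y+\cN=-F,\qquad F:=P_s+\Delta P+f(P).
\end{equation}
Write $f'(P)=\sum_{j\geq0}V_j(s/\sigma)^j$ and $F=\sum_{j\geq M}F_j(s/\sigma)^j$. Then
\begin{equation}\label{eq:V}
\begin{gathered}
|V_0-V|\leq Cr^{\gamma-2},\qquad|V_j|\leq C\eps j^{-4}r^{\gamma-2}\quad(j\geq1),\\
\|F_M\|\leq M+1,\qquad|F_j|\leq Cj^{-4}r^{2\gamma-2-m}\quad(j>M).
\end{gathered}
\end{equation}
To see this, expand in powers of $P/\phi_0-1$ for fixed $x$, in the convolution algebra $\ell^1$ with weight $(1+j)^4$. Note that $F_M=-(M+1)\sigma^M\phi_{M+1}$, and that only powers of degree at least two contribute to $F_j$ for $j>M$.

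Define $\lambda$ and $\cM$ by \eqref{eq:lambda}. By \eqref{eq:adm}, $\|Y\|\leq(\sigma/M)^{2/\eta}(s/\sigma)^M$. So all conclusions of Proposition \ref{pro:deficit} hold for $s\leq\sigma$, and
\begin{equation}\label{eq:small}
\lambda^\theta\leq C(\sigma/M)^4(s/\sigma)^{2\eta M},\qquad\int_0^\sigma(\sigma/s)^{2M}\cM^2ds\leq\Lambda.
\end{equation}

Let $\zeta(s)$ be smooth and nonincreasing, with $\zeta=1$ for $s\leq(1-1/M)\sigma$, $\zeta=0$ for $s\geq\sigma$, and $|\zeta'|\leq2M/\sigma$. Put $h_k:=\sigma^k\phi_k$ for $k>M$ and $h_k:=0$ for integers $k\leq M$. For all $s>0$, we define the normalized remainders $g_k$ by
\[
\psi_k:=(\sigma/s)^k\zeta,\qquad g_k:=\psi_kY-\sum_{i\geq1}h_{k-i}(\sigma/s)^i,
\]
so that $g_k=h_k+(s/\sigma)g_{k+1}$. By \eqref{eq:rem}, $g_k\to h_k$ in $H_0^1(\Omega)$ as $s\to0$. Also $g_k\to0$ as $s\to\infty$.

At each $x\in\Omega\setminus\{0\}$ we have $\cN=O(s^{2M+2})$. Comparing Taylor coefficients in \eqref{eq:Yeq} therefore gives
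\begin{equation}\label{eq:rec}
\frac{k+1}\sigma h_{k+1}+\Delta h_k+\sum_{j\geq0}V_jh_{k-j}=-F_k\qquad(M\leq k\leq N).
\end{equation}
Let $M<k\leq N$. We multiply \eqref{eq:Yeq} by $\zeta$, subtract its Taylor polynomial of degree $k-1$, and divide by $(s/\sigma)^k$. The result is the equation
\begin{equation}\label{eq:g}
X_k+\Delta g_k+\sum_{j\geq0}V_jg_{k-j}+\psi_k\cN=H_k\qquad(0<s<\infty),
\end{equation}
where
\[
\begin{aligned}
X_k&:=\frac ks(g_k-h_k)+\partial_sg_k,\\
H_k&:=(\sigma/s)^k\Big(\zeta'Y-\zeta F+\sum_{M\leq j<k}F_j(s/\sigma)^j\Big).
\end{aligned}
\]
By \eqref{eq:V}, $\|H_k\|\leq\Lambda\min\{1,\sigma/s\}$. The quantity to be estimated is $\beta:=\max_{M<k\leq N}\beta_k$, where
\[
\beta_k^2:=\|\nabla h_k\|^2+\int_0^\infty\Big(\|\partial_sg_k\|^2+\frac k{s^2}\|g_k-h_k\|^2+\frac ks\psi_k^2\lambda^{2a}\Big)ds.
\]
It is finite by \eqref{eq:rem}. For the last term, note that $\lambda^{a-\theta}=O(s^{M+1})$ by Hardy's inequality and that $a/(a-\theta)>1+\eta$.

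For $s>\sigma$ and $k\leq N$, the definition of $g_k$ gives
\begin{equation}\label{eq:far}
\|\nabla g_k(s)\|+\int_s^\infty\|\nabla\partial_sg_k\|\leq\frac{2\sigma\beta}{s-\sigma}.
\end{equation}
Since $\|g_k(s)-h_k\|\leq\sqrt s\,\beta$ for $M<k\leq N$, the choice $s=\sqrt\sigma$ yields
\begin{equation}\label{eq:hL2}
\|h_k\|\leq C\sigma^{1/4}\beta.
\end{equation}
We also write \eqref{eq:g} in the form
\begin{equation}\label{eq:Lg}
X_k+Lg_k=G_k-\psi_k\cN,\qquad G_k:=H_k-(V_0-V)g_k-\sum_{j\geq1}V_jg_{k-j}.
\end{equation}
For a function of $s>0$, let $[\,\cdot\,]$ denote its norm in $L^\infty+L^2(ds/s)$.

\begin{lemma}\label{lem:lower}
We have $[\,\|r^{\theta-1}g_k\|\,]\leq C(\beta+\Lambda)$ for all $k\leq N$. For $M<k\leq N$,
\[
\big[\,\|r^{1+\theta-\gamma}G_k\|+\|g_k\|_{H^1(B_{2r_0}\setminus B_{r_0})}\big]\leq C(\beta+\Lambda).
\]
\end{lemma}

\begin{proof}
For $k\leq M$ we have $|g_k|\leq|g_{M+1}|$. So $\beta':=\sup_{k\leq N}[\,\|r^{\theta-1}g_k\|\,]$ is finite, and it suffices to consider $M<k\leq N$. By \eqref{eq:V},
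\begin{equation}\label{eq:G}
[\,\|r^{1+\theta-\gamma}G_k\|\,]\leq C\beta'+\Lambda.
\end{equation}
The range $s\geq2\sigma$ is covered by \eqref{eq:far}. For $s\leq2\sigma$, put $\ell:=\sqrt{s/k}$ and
\[
\varphi(s):=\ell\|X_k\|+\ell^{-1}\|g_k-h_k\|+\psi_k\lambda^a.
\]
Then $\int\varphi^2\,ds/s\leq C\beta^2$. By Hardy's inequality for $h_k$, we have $\|r^{\theta-1}g_k\|_{\Omega\setminus B_\ell}\leq C(\beta+\varphi)$. Lemma \ref{lem:weight} with $\vartheta=-\theta$, \eqref{eq:Lg} and \eqref{eq:N} then give
\[
\|r^{\theta-1}g_k\|\leq C(\beta+\varphi)+C\sigma^{\gamma/2}\|r^{1+\theta-\gamma}G_k\|.
\]
With \eqref{eq:G}, this implies $\beta'\leq C(\beta+\Lambda)$ for small $\sigma$.

Finally, test \eqref{eq:Lg} with $\chi^2(g_k-h_k)$, where $\chi\in C_0^\infty(\Omega\setminus\{0\})$ is a fixed cut-off function. Since $\|X_k\|\|g_k-h_k\|\leq\varphi^2$, we get
\[
\|\chi\nabla g_k\|\leq C\big(\beta+\varphi+\|r^{1+\theta-\gamma}G_k\|\big),
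\]
which gives the last estimate.
\end{proof}

The Carleman identity below contains the quadratic form of $L$ at $h_k$, and this form is indefinite on radial functions. We therefore estimate the radial part of $h_k$ separately. Let $\chi\in C_0^\infty(B_{2r_0})$ be radial and equal to $1$ in $B_{r_0}$.

\begin{lemma}\label{lem:hankel}
For $M<k\leq N$, we have $\|\chi\bar h_k/r\|\leq C(M^{-1/2}+\sigma^{\theta/10})(\beta+\Lambda)$.
\end{lemma}

\begin{proof}
For $\xi>0$, the function $e_\xi:=r^{-(n-2)/2}J_{\ii\omega}(\xi r)$ solves $Le_\xi=-\xi^2e_\xi$. Here $J_{\ii\omega}$ is the Bessel function, and $|J_{\ii\omega}(z)|\leq C\min\{1,z^{-\theta}\}$. Put $\hat g(\xi):=\int\chi ge_\xi\,dx$.

For fixed $s$ we have $|g_k|+r|\nabla g_k|=O(r^{-m})$. So the boundary term in Green's formula on a small sphere is $O(r^a)$, and \eqref{eq:Lg} gives
\[
\frac ks(\hat g_k-\hat h_k)+\partial_s\hat g_k-\xi^2\hat g_k=\Psi:=\int\big(\chi G_k-\chi\psi_k\cN+2\nabla\chi\cdot\nabla g_k+g_k\Delta\chi\big)e_\xi.
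\]
Multiplying by $s^ke^{-\xi^2s}$ and integrating, we obtain
\begin{equation}\label{eq:average}
\xi^2\hat h_k(\xi)=-\int_0^\infty\frac{(\xi^2s)^{k+1}}{k!}e^{-\xi^2s}\,\Psi(\xi,s)\frac{ds}s.
\end{equation}
By \eqref{eq:N}, the Schwarz inequality and $2\theta<\gamma$,
\[
|\Psi|\leq C\psi_k\lambda^a+C\xi^{-\theta}\big(\|r^{1+\theta-\gamma}G_k\|+\|g_k\|_{H^1(B_{2r_0}\setminus B_{r_0})}\big).
\]
The kernel in \eqref{eq:average} has mass one on the multiplicative group. For $\xi\geq\xi_0:=\sigma^{-1/10}$ we use Young's convolution inequality and Lemma \ref{lem:lower}. For $\xi\leq\xi_0$ we use $|\hat h_k|\leq C\|h_k\|$ and \eqref{eq:hL2}. Together these give
\begin{equation}\label{eq:hat}
\Big(\int_0^\infty|\xi\hat h_k|^2\xi\,d\xi\Big)^{1/2}\leq C\big(k^{-1/2}+\xi_0^{-\theta}+\xi_0^2\sigma^{1/4}\big)(\beta+\Lambda).
\end{equation}

Let $\varphi:=r^{(n-2)/2}\chi\bar h_k$. From $(z^{\nu+1}J_{\nu+1})'=z^{\nu+1}J_\nu$ we get
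\[
\xi\hat h_k(\xi)=-|S^{n-1}|\int_0^\infty\Big(\varphi'-\frac{\ii\omega}r\varphi\Big)J_{1+\ii\omega}(\xi r)\,r\,dr.
\]
For $\operatorname{Re}\nu>-1$, the Hankel transform with kernel $J_\nu(\xi r)$ is bounded on $L^2(r\,dr)$ and is its own inverse \cite[Proposition 4.5]{DR17}. As $\varphi$ is real, $|\varphi'-\ii\omega\varphi/r|^2\geq\omega^2\varphi^2/r^2$. So the left-hand side of \eqref{eq:hat} is at least $c\|\chi\bar h_k/r\|$.
\end{proof}

We can now prove the Carleman estimate.

\begin{lemma}\label{lem:carleman}
If $\eps$, $\sigma$ and $1/M$ are small enough, then $\beta\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $M<k\leq N$. We test \eqref{eq:g} with $\partial_sg_k\in H_0^1(\Omega)$ and integrate over $0<s<\infty$. This gives
\begin{equation}\label{eq:carleman}
\begin{aligned}
&\int_0^\infty\Big(\|\partial_sg_k\|^2+\frac k{2s^2}\|g_k-h_k\|^2\Big)ds+\frac12\int_\Omega\big(|\nabla h_k|^2-V_0h_k^2\big)\\
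&\qquad+\int_0^\sigma\psi_k\langle\cN,\partial_sg_k\rangle\,ds=\int_0^\infty\langle H_k,\partial_sg_k\rangle\,ds-\sum_{j\geq1}I_j,
\end{aligned}
\end{equation}
where $I_j:=\int_0^\infty\langle V_jg_{k-j},\partial_sg_k\rangle\,ds$. The term with $H_k$ is at most $\Lambda\beta$. We treat the others in turn.

\emph{The quadratic form.} Extend $h_k$ by zero. For even functions with vanishing spherical means, Hardy's inequality holds with the constant $(n-2)^2/4+2n$, and $2n>\omega^2$. By \eqref{eq:V}, it follows that
\begin{equation}\label{eq:form}
\int_\Omega\big(|\nabla h_k|^2-V_0h_k^2\big)\geq c\|\nabla h_k\|^2-C\|\chi\bar h_k/r\|^2-C\|h_k\|^2.
\end{equation}

\emph{The nonlinear term.} Write $g_k=\psi_kY-\pi$ with $\pi:=\sum_{i\geq1}h_{k-i}(\sigma/s)^i$. We have $\partial_s\cG=\cN Y_s+\cG_PP_s$, and $\psi_k^2\int|\cG|\to0$ as $s\to0$. Hence
\[
\begin{aligned}
\int_0^\sigma\psi_k\langle\cN,\partial_s(\psi_kY)\rangle\,ds&=\int_0^\sigma(-\psi_k\psi_k')\int_\Omega(2\cG-Y\cN)\,dxds\\
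&\quad-\int_0^\sigma\psi_k^2\int_\Omega\cG_PP_s\,dxds.
\end{aligned}
\]
By homogeneity, $P\cG_P=(p+1)\cG-Y\cN$. So \eqref{eq:P} and \eqref{eq:N} give $\int_\Omega|\cG_PP_s|\leq C\lambda^{2a}/s$. Moreover,
\[
\frac ks\psi_k^2\leq-\psi_k\psi_k'\leq\Lambda(\sigma/s)^{2k+1},\qquad2k+1\leq2M+4\eta M.
\]
For large $M$, the deficit estimate \eqref{eq:deficit} and \eqref{eq:small} now yield
\begin{equation}\label{eq:good}
\int_0^\sigma\psi_k\langle\cN,\partial_s(\psi_kY)\rangle\,ds\geq c\int_0^\sigma\frac ks\psi_k^2\lambda^{2a}ds-\Lambda.
\end{equation}
Next, \eqref{eq:rec} and Lemma \ref{lem:weight} with $\vartheta=\theta$ give $\|r^{-1-\theta}h_i\|\leq C(M/\sigma)(\beta+1)$ for $i<N$. Thus, for $s\leq\sigma$,
\[
\|r^{-1-\theta}s\partial_s\pi\|\leq C(M/\sigma)^3(\beta+1)(\sigma/s)^{\eta M}.
\]
By \eqref{eq:N} and \eqref{eq:small},
\begin{equation}\label{eq:cross}
\int_0^\sigma\psi_k|\langle\cN,\partial_s\pi\rangle|\,ds\leq C\sigma(\beta+1)\int_0^\sigma\psi_k\lambda^a\Big(\frac s\sigma\Big)^{\eta M}\frac{ds}s\leq C\sigma(\beta+1)^2.
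\end{equation}

\emph{The terms $I_j$.} By \eqref{eq:V},
\[
|\langle V_jg,h\rangle|\leq C\eps j^{-4}\|r^{\theta-1}g\|\|r^{\theta-1}h\|.
\]
Let $s_j:=(1+1/j)\sigma$. By \eqref{eq:far}, the range $s\geq s_j$ contributes at most $C\eps j^{-2}\beta^2$ to $|I_j|$. For $s\leq s_j$ we have $(s/\sigma)^j\leq e$, and we write
\[
g_{k-j}=(s/\sigma)^jg_k+\pi_j,\qquad\pi_j:=\sum_{i=0}^{j-1}h_{k-j+i}(s/\sigma)^i.
\]
Here $\|\nabla\pi_j\|\leq Cj\beta$ and $\|\nabla\partial_s\pi_j\|\leq Cj^2\beta/\sigma$. Integration by parts turns the rest of $I_j$ into
\[
\begin{aligned}
&\Big(\frac12\Big(\frac s\sigma\Big)^j\langle V_jg_k,g_k\rangle+\langle V_j\pi_j,g_k\rangle\Big)\Big|_{s=0}^{s=s_j}\\
&\qquad-\int_0^{s_j}\Big(\frac j2\Big(\frac s\sigma\Big)^j\langle V_jg_k,g_k\rangle+\langle V_js\partial_s\pi_j,g_k\rangle\Big)\frac{ds}s.
\end{aligned}
\]
We estimate the boundary terms by \eqref{eq:far} and the integral by Lemma \ref{lem:lower}. This gives $|I_j|\leq C\eps j^{-2}(\beta+\Lambda)^2$.

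We insert these bounds and \eqref{eq:form}--\eqref{eq:cross} into \eqref{eq:carleman}, and apply Lemma \ref{lem:hankel} and \eqref{eq:hL2}. Taking the maximum over $k$, we arrive at
\[
\beta^2\leq C\big(\eps+M^{-1}+\sigma^{\theta/5}\big)(\beta+\Lambda)^2+\Lambda(\beta+1).
\]
Since $\beta$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:step}]
Fix $\eps$ and $\sigma_*$ so that Lemma \ref{lem:carleman} applies for large $M$. We claim that there is an integer $K\geq1$, independent of $M$ and $\sigma$, such that
\begin{equation}\label{eq:star}
\|h_k\|_*\leq\Lambda\qquad(k\leq N-K).
\end{equation}
Suppose that $\|r^{-1-\vartheta}h_k\|\leq\Lambda$ for all $k\leq N'$, where $N'\leq N$. By Lemma \ref{lem:carleman}, this holds for $\vartheta=0$ and $N'=N$. Put $\vartheta':=\min\{\vartheta+\gamma,a+\gamma\}\in(0,\kappa_2)$. By \eqref{eq:rec} and \eqref{eq:V}, $\|r^{1-\vartheta'}Lh_k\|\leq\Lambda$ for $k\leq N'-1$. By \eqref{eq:coef}, $r^{-1-\vartheta'}h_k\in L^2$. So Lemma \ref{lem:weight} gives $\|r^{-1-\vartheta'}h_k\|\leq\Lambda$ for $k\leq N'-1$.

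After finitely many steps we reach $\vartheta=a+\gamma$. Then the quadratic mean of $h_k$ on each dyadic annulus is at most $\Lambda r^{\gamma-m}$. We now apply scaled $W^{2,\nu}$ estimates to \eqref{eq:rec}, on the annuli and up to $\partial\Omega$, and raise $\nu$ by the Sobolev inequality. Each application costs one index and a factor $CM/\sigma$. After a number of applications depending only on $n$, we obtain \eqref{eq:star}.

Let $M':=N-K$, so that $(1+\eta/2)M\leq M'<N$ for large $M$. If $1\leq K_*\leq M$, then $\sigma'\leq(1-1/M)\sigma$ and $\sigma'/M'\geq(\sigma/M)^2/2$. For $s\leq\sigma'$ we have $\zeta=1$, and hence $\partial_sR_{M'}=(s/\sigma)^{M'}X_{M'}$. By Lemma \ref{lem:carleman} and \eqref{eq:star}, each of the quantities
\[
\sigma'^k\|\phi_k\|_*\quad(M<k\leq M'),\qquad\sigma'^{M'}\|\phi_{M'+1}\|,\qquad\int_0^{\sigma'}(\sigma'/s)^{2M'}\|\partial_sR_{M'}\|^2ds
\]
is at most $\Lambda(\sigma/M)^{K_*}$. The exponent in $\Lambda$ does not depend on $K_*$. We choose $K_*$ large and then $M_*\geq K_*$ large. Then \eqref{eq:adm} holds for $(M',\sigma')$, the conditions with $k\leq M$ being inherited from $(M,\sigma)$.
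\end{proof}

It remains to iterate.

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that the blow-up is of type II. Then \eqref{eq:assume} holds by Proposition \ref{pro:limits} (iii). Fix an integer $M_0>\max\{M_*,2/\eta\}$. By Proposition \ref{pro:expansion}, $(M_0,\sigma_0)$ is admissible for some small $\sigma_0\leq\sigma_*$. Proposition \ref{pro:step} produces admissible pairs $(M_i,\sigma_i)$ with $M_{i+1}\geq(1+\eta/2)M_i$ and
\[
\log\frac1{\sigma_{i+1}}=\Big(1+\frac{K_*}{M_i}\Big)\log\frac1{\sigma_i}+\frac{K_*\log M_i}{M_i}.
\]
As $\sum_iM_i^{-1}\log M_i<\infty$, the sequence $\sigma_i$ decreases to a limit $\sigma_\infty>0$.

Fix $0<s<\sigma_\infty$. By \eqref{eq:adm} and \eqref{eq:P}, at time $T-s$ we have
\[
\|u-P_{M_i}\|\leq(s/\sigma_\infty)^{M_i}\to0,\qquad P_{M_i}\geq\phi_0/2\geq cr^{-m}d.
\]
So $u$ is unbounded at time $T-s<T$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:profile}]
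The first assertion is contained in Proposition \ref{pro:limits} (i). By Theorem \ref{th:main}, the orbit of $w$ is precompact in $C_{\rm loc}(\R^n)$, so its set of limits is connected. Comparison with the ordinary differential equation gives $w(0,\tau)\geq(p-1)^{-1/(p-1)}$. By Proposition \ref{pro:limits} (ii), every limit is therefore a positive, bounded, radial solution of \eqref{eq:profile}. For $p_S<p<p_{JL}$, Pol\'a\v cik--Quittner \cite{PQ20} proved that \eqref{eq:profile} has only countably many positive classical radial solutions. Hence the set of limits is a single point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN67} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967), 207--229.

\bibitem{Ca12} X. Cabr\'e, \emph{Uniqueness and stability of saddle-shaped solutions to the Allen--Cahn equation}, J. Math. Pures Appl. \textbf{98} (2012), 239--256.

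\bibitem{Co17} C. Collot, \emph{Nonradial type II blow up for the energy-supercritical semilinear heat equation}, Anal. PDE \textbf{10} (2017), 127--252.

\bibitem{CMR20} C. Collot, F. Merle and P. Rapha\"el, \emph{Strongly anisotropic type II blow up at an isolated point}, J. Amer. Math. Soc. \textbf{33} (2020), 527--607.

\bibitem{CRS19} C. Collot, P. Rapha\"el and J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. \textbf{260} (2019).

\bibitem{dPMW21} M. del Pino, M. Musso and J. Wei, \emph{Geometry driven type II higher dimensional blow-up for the critical heat equation}, J. Funct. Anal. \textbf{280} (2021), 108788.

\bibitem{dPMWZ} M. del Pino, M. Musso, J. Wei and Y. Zhou, \emph{Collapsing-tube type II blow-up for the energy-supercritical heat equation}, arXiv:2607.16733.

\bibitem{DR17} J. Derezi\'nski and S. Richard, \emph{On Schr\"odinger operators with inverse square potentials on the half-line}, Ann. Henri Poincar\'e \textbf{18} (2017), 869--928.

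\bibitem{FM85} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. \textbf{34} (1985), 425--447.

\bibitem{GK87} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. \textbf{36} (1987), 1--40.

\bibitem{GMS04} Y. Giga, S. Matsui and S. Sasayama, \emph{Blow up rate for semilinear heat equations with subcritical nonlinearity}, Indiana Univ. Math. J. \textbf{53} (2004), 483--514.

\bibitem{HV94} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994), 141--145.

\bibitem{Ka63} S. Kaplan, \emph{On the growth of solutions of quasi-linear parabolic equations}, Comm. Pure Appl. Math. \textbf{16} (1963), 305--330.

\bibitem{Ko67} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. \textbf{16} (1967), 209--292.

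\bibitem{MM04} H. Matano and F. Merle, \emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation}, Comm. Pure Appl. Math. \textbf{57} (2004), 1494--1541.

\bibitem{MM09} H. Matano and F. Merle, \emph{Classification of type I and type II behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. \textbf{256} (2009), 992--1064.

\bibitem{MM11} H. Matano and F. Merle, \emph{Threshold and generic type I behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. \textbf{261} (2011), 716--748.

\bibitem{MTZ} H. Miura, J. Takahashi and E. Zhanpeisov, \emph{Blow-up rate for the subcritical semilinear heat equation in non-convex domains}, arXiv:2510.17229.

\bibitem{Mi11} N. Mizoguchi, \emph{Nonexistence of type II blowup solution for a semilinear heat equation}, J. Differential Equations \textbf{250} (2011), 26--32.

\bibitem{PQ20} P. Pol\'a\v cik and P. Quittner, \emph{On the multiplicity of self-similar solutions of the semilinear heat equation}, Nonlinear Anal. \textbf{191} (2020), 111639.

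\bibitem{Qu18} P. Quittner, \emph{Uniqueness of singular self-similar solutions of a semilinear parabolic equation}, Differential Integral Equations \textbf{31} (2018), 881--892.

\bibitem{Qu21} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. \textbf{170} (2021), 1113--1136.

\bibitem{QS} P. Quittner and Ph. Souplet, \emph{Oscillatory blow-up and gradient estimates for semilinear heat equations}, arXiv:2608.14257.

\bibitem{Se18} Y. Seki, \emph{Type II blow-up mechanisms in a semilinear heat equation with critical Joseph--Lundgren exponent}, J. Funct. Anal. \textbf{275} (2018), 3380--3456.

\bibitem{We99} G. S. Weiss, \emph{Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems}, SIAM J. Math. Anal. \textbf{30} (1999), 623--644.

\end{thebibliography}

\end{document}
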